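\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hd}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\FF}{\mathbf F}
\newcommand{\EE}{\mathbf E}
\newcommand{\Y}{\mathbf Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\res}{\llcorner}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Plateau's laws for minimizers of parametric elliptic functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

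\begin{document}

\begin{abstract}
We describe the singular set of solutions of the anisotropic Plateau problem. For integrands close to the area, in any dimension $d$ and any codimension, the singular set has locally finite $\Hd^{d-1}$ measure. Outside a closed set of smaller dimension it is a smooth manifold along which three smooth sheets meet. For surfaces in $\R^3$ the remaining points are isolated and tetrahedral. For an arbitrary elliptic integrand in codimension one we prove an $\e$-regularity theorem near calibrated triple junctions, and we show that such junctions always exist.
\end{abstract}

\maketitle

\section{Introduction and Main Results}\label{intro}

The existence of sets that span a given boundary and minimize an anisotropic energy is by now well understood. De Philippis, De Rosa and Ghiraldin \cite{DDG} gave a general compactness principle and used it to solve Reifenberg's problem; see also \cite{Alm68,HP,FK}. Much less is known about the shape of the solutions. Almgren \cite{Alm76} proved that a $d$-dimensional minimizer is smooth outside an $\Hd^d$-negligible closed set. This paper is about that set.

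For the area the answer is given by Plateau's laws. Taylor \cite{Tay1} proved that soap films in $\R^3$ meet in threes along curves, and that these curves meet in fours at isolated points. Simon \cite{Sim93} proved the regularity of triple junctions in every dimension and codimension; see \cite{CES} for polyhedral singularities and \cite{DG} for the boundary. These proofs depend on the monotonicity formula. By a theorem of Allard \cite{All74}, such a formula is available only for linear images of the area, and these are the integrands to which Taylor extended her theorem in \cite{Tay2}. The recent anisotropic Michael--Simon inequality \cite{FT,DGPR} and Allard theorem \cite{DFT} replace monotonicity near flat points, but do not describe junctions. We know of no earlier regularity theorem at the singular points of minimal sets of dimension $d\ge2$ for other integrands.

\medskip

We now fix notation. Let $2\le d<n$, let $G$ be the Grassmannian of unoriented $d$-planes in $\R^n$, and let $U\subset\R^n$ be open. An \emph{integrand} is a smooth function $F:U\times G\to(0,\infty)$, and the energy of a $d$-rectifiable set is
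\[
\FF(K)=\int_KF(x,T_xK)\,d\Hd^d(x).
\]
We call $F$ \emph{autonomous} if it does not depend on $x$, and we put $\lambda(F)=\|D_xF\|_{C^2}$. Following Almgren, $F$ is \emph{elliptic} with constant $c>0$ if the energy $\FF^x$ of each $F(x,\cdot)$ satisfies
\[
\FF^x(M)-\FF^x(D)\ge c\,\big(\Hd^d(M)-\Hd^d(D)\big)
\]
whenever $D$ is a flat $d$-disk and $M\supset\partial D$ is a compact rectifiable set that does not retract onto $\partial D$. We write $\cF_\Lambda$ for the integrands with $\|F\|_{C^3}\le\Lambda$, $F\ge1/\Lambda$ and ellipticity constant $1/\Lambda$. Small $C^2$ perturbations of the area $F\equiv1$ are elliptic with a uniform constant \cite[IV.1]{Alm76}.

\begin{definition}[Minimal sets]\label{d:min}
Let $K\subset U$ be relatively closed and $d$-rectifiable, with $\Hd^d\res K$ locally finite and of support $K$. We say that $K$ is \emph{$F$-minimal} in $U$ if
\[
\FF(K\cap B)\le\FF(g(K\cap B))
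\]
for every closed ball $B\subset U$ and every Lipschitz map $g$ that is the identity outside $B$ and sends $B$ into itself. The \emph{singular set} $\Sing K$ consists of the points of $K$ near which $K$ is not a smooth embedded manifold.
\end{definition}

We say that $K$ is \emph{$\eta$-close} to a set $Z$ in $B_r(x)$ if every point of either set in $B_r(x)$ is within distance $\eta r$ of the other set.

\begin{definition}[Junctions]\label{d:junction}
A \emph{junction} is a cone $\Y=H_1\cup H_2\cup H_3$ with $H_j=L+[0,\infty)e_j$, where the \emph{spine} $L$ is a $(d-1)$-dimensional subspace and $e_1,e_2,e_3\in L^\perp$ are distinct unit vectors. It is \emph{balanced} for an autonomous $F$ if
\begin{equation}\label{balance}
\sum_{j=1}^3Df(e_j)=0,\qquad\text{where }f(e)=|e|\,F(L+\R e)\text{ for }e\in L^\perp\setminus\{0\}.
\end{equation}
It is \emph{standard} if it is balanced for the area, that is, if the $e_j$ are coplanar and meet at $120^\circ$.

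A point $x\in K$ is a \emph{junction point} if near $x$ the set $K$ is the union of three smooth manifolds with a common smooth boundary through $x$, otherwise disjoint, whose tangent half-planes at each boundary point $p$ form a junction balanced for $F(p,\cdot)$.
\end{definition}

Condition \eqref{balance} says that $\Y$ is stationary: the first variation of $\Y$ along a vector field $X$ is $-\int_LX\cdot\sum_jDf(e_j)$. Our main result is the following.

\begin{theorem}\label{thm:A}
For every $\gamma\in(0,1)$ there is $\delta=\delta(n,d,\gamma)>0$ with the following property. Let $F$ be an integrand with $\|F(x,\cdot)-1\|_{C^3(G)}\le\delta$ for all $x\in U$, and let $K$ be $F$-minimal in $U$. Let $S$ be the relatively closed set of singular points of $K$ that are not junction points.
\begin{itemize}
\item[(i)] For every compact $A\subset U$ there is $C$ such that, for $0<t<1$, the set $A\cap\Sing K$ can be covered by $Ct^{-(d-1)}$ balls of radius $t$. In particular $\Hd^{d-1}(A\cap\Sing K)<\infty$.
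\item[(ii)] The set $A\cap S$ can be covered by $Ct^{-(d-2+\gamma)}$ balls of radius $t$. Thus $\Sing K$ is a smooth $(d-1)$-manifold of junction points outside a closed set of dimension at most $d-2+\gamma$.
\item[(iii)] If $d=2$ and $n=3$, then $S$ is discrete. In all small balls centered at $x\in S$, the set $K$ is $\gamma$-close to the cone over the edges of a regular tetrahedron centered at $x$. Exactly four curves of junction points end at $x$, and they have finite length near $x$.
\end{itemize}
\end{theorem}

\begin{remark}
The solutions of Reifenberg's problem found in \cite[Section 3]{DDG} are $F$-minimal away from the boundary, as observed there. Integrands close to the area satisfy the atomic condition of that paper \cite{DT}. So for these integrands Theorem \ref{thm:A} improves the almost everywhere regularity of the solutions to a structure theorem. The exponent $d-1$ is optimal: by Lemma \ref{l:basic}, a minimal set close to a junction has a singular set of positive $\Hd^{d-1}$ measure. After a linear change of variables the theorem applies near any linear image of the area.
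\end{remark}

In codimension one we can treat integrands that are far from the area. When $n=d+1$ we view an autonomous $F$ as an even, one-homogeneous function of the normal vector; ellipticity then means that $D^2F(\nu)$ is positive definite on $\nu^\perp$. Given a junction, let $J$ be a rotation by $\pi/2$ in the plane $L^\perp$, and put
\[
\nu_j=Je_j,\qquad \xi_j=DF(\nu_j),\qquad \tau=\xi_1+\xi_2+\xi_3 .
\]
The junction is balanced if and only if $\tau\in L$. We call it \emph{calibrated} if $\tau=0$. This is the paired calibration condition of Lawlor and Morgan \cite{LM}.

\begin{theorem}\label{thm:B}
Let $n=d+1$ and let $F_0$ be any autonomous elliptic integrand.
\begin{itemize}
\item[(i)] Every hyperplane through the origin contains a face of a junction calibrated for $F_0$.
\item[(ii)] For each such junction $\Y_0$ there is $\eta>0$ with the following property. If $\|F-F_0\|_{C^3}\le\eta$, and $K$ is $F$-minimal and $\eta$-close to $\Y_0$ in $B_2$, then $K\cap B_{1/200}$ consists of three smooth sheets meeting along a smooth manifold of junction points.
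\end{itemize}
\end{theorem}

Both theorems use a third one, valid in every codimension. To state it we parametrize perturbations of a junction $\Y$. Let $T_j$ be the plane of $H_j$, let $P_j$ be the orthogonal projection onto $T_j^\perp$, and set
\[
N=T_1^\perp\times T_2^\perp\times T_3^\perp,\qquad\cV=\{(P_1V,P_2V,P_3V):V\in L^\perp\}\subset N .
\]
The map $V\mapsto(P_jV)_j$ is injective; let $\ell:N\to L^\perp$ be its left inverse that vanishes on $\cV^\perp$. A field $v=(v_1,v_2,v_3):L\times[0,\infty)\to N$ is \emph{admissible} if $v(y,0)\in\cV$ for all $y$. It defines a map on $\Y$, continuous across $L$, by
\begin{equation}\label{phi}
\varphi_v(y+\rho e_j)=y+\big(\rho+e_j\cdot\ell v(y,\rho)\big)e_j+v_j(y,\rho).
\end{equation}
For small Lipschitz $v$ let $\EE(v)$ be the energy of $\varphi_v(\Y)$, computed locally. If $F$ is autonomous, $\EE(v)$ is the integral of a smooth function of $Dv$. Its second variation $\cQ$ at $v=0$ is therefore the integral of a constant symmetric bilinear form in the gradients.

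\begin{definition}
A balanced junction is \emph{strictly stable} if $\cQ(v,v)\ge c\int|Dv|^2$ for some $c>0$ and all compactly supported admissible $v$.
\end{definition}

For the area, $\cQ(v,v)=\int|Dv|^2$, because the tangential part of the differential of $\varphi_v-\mathrm{id}$ has rank at most one. So standard junctions are strictly stable.

\begin{theorem}\label{thm:C}
Let $F_0\in\cF_\Lambda$ be autonomous and let $\cC$ be a compact family of junctions that are balanced and strictly stable for $F_0$. For all sufficiently small $\eta>0$ the following holds. Let $F\in\cF_\Lambda$ satisfy $\|F-F_0\|_{C^3}\le\eta$, and let $K$ be $F$-minimal in $B_2$ with $0\in\Sing K$. Suppose that for all $x\in B_1\cap\Sing K$ and $r\le1$, the set $K$ is $\eta$-close in $B_r(x)$ to $x+\Y$ for some $\Y\in\cC$.

Then in $B_{1/20}$ we have $K=\varphi_v(\Y)$ for a junction $\Y$ and a smooth admissible $v$ with $\Lip v\le C\eta^{1/2}$, and all singular points in $B_{1/20}$ are junction points.
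\end{theorem}

Simon's proof uses monotonicity to show that the excess does not concentrate at the spine. In Theorem \ref{thm:C} we build this into the definition of the excess, by a weight on small scales, in the spirit of Schauder estimates by scaling \cite{Sim97}. Coupling the three sheets on one half-space, as in \eqref{phi}, goes back to Kinderlehrer, Nirenberg and Spruck \cite{KNS}. It remains to verify the hypothesis of flatness at all scales. Near the area we inherit it from the theorems of Simon and Taylor. In codimension one we obtain it from a decay estimate for a calibrated excess, by Lipschitz approximation and comparison in the manner of De Giorgi and Almgren.

\begin{remark}
We do not obtain a bound on the whole singular set for integrands far from the area, where balanced junctions can be unstable (Remark \ref{r:unstable}). We also make no claim about uniqueness of blow-ups at points of $S$.
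\end{remark}

\section{Proof of Theorem \ref{thm:C}}\label{s:C}

We use two known facts about an $F$-minimal set $K$ with $F\in\cF_\Lambda$. The constants depend only on $n,d,\Lambda$.

\begin{itemize}
\item[(P1)] \emph{Density bounds} \cite{Alm76,DS}. If $x\in K$ and $B_{2r}(x)\subset U$, then $cr^d\le\Hd^d(K\cap B_r(x))\le Cr^d$.
\item[(P2)] \emph{Almgren's regularity theorem} \cite[III, IV]{Alm76}. There is $\bar\eta>0$ such that, if $K$ is $\eta$-close in $B_r(x)\subset U$ to a $d$-plane through $x$ and $\eta+\lambda(F)r\le\bar\eta$, then $K\cap B_{r/2}(x)$ is the graph of a smooth function $u$ over that plane, and
\[
|Du|+r|D^2u|\le C(\eta+\lambda(F)r).
\]
\end{itemize}
In (P2), the usual hypothesis on the mass follows from flatness, by comparing $K$ with its projection to the plane. The linear estimate is the Schauder estimate for the Euler--Lagrange system.

We write $\pi$ for the orthogonal projection onto $L$ and $p^\perp=p-\pi p$. All junctions below lie in a fixed compact neighbourhood $\cC'$ of $\cC$, on which constants may depend. The distance $|\Y-\Y'|$ between junctions is the distance between their data $(L,e_1,e_2,e_3)$, up to relabelling. The angles between faces are bounded below. Hence, if translates of $\Y$ and $\Y'$ are $\eta$-close in a unit ball centered on one of the spines, then $|\Y-\Y'|\le C\eta$ and the spines are $C\eta$-close there. We identify the pairs $(N,\cV)$ of nearby junctions by linear isomorphisms near the identity. Finally,
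\[
Q=\{(y,\rho):|y|<1/10,\ 0\le\rho<1/10\}.
\]

A \emph{Jacobi field} is an admissible $v\in H^1$ with $\cQ(v,w)=0$ for all compactly supported admissible $w$.

\begin{lemma}\label{l:linear}
Let $\Y\in\cC$.
\begin{itemize}
\item[(a)] A Jacobi field $v$ on the half-ball $B_s^+$ is smooth up to $\{\rho=0\}$, and $\|Dv\|_{C^1(B^+_{s/2})}\le C(s)\|Dv\|_{L^2}$. Its linear part at the origin is a Jacobi field.
\item[(b)] If $F$ is autonomous and $C^3$-close to $F_0$, and $\Y'$ is close to $\Y$, there is a junction balanced for $F$ at distance at most $C|\sum_jDf(e_j')|$ from $\Y'$.
\item[(c)] Let $F_k\to F_0$ in $C^3$ be autonomous, let $\Y_k\to\Y$ be balanced for $F_k$, and let $\e_k\to0$. If $v^0$ is a linear Jacobi field, there are junctions balanced for $F_k$ at distance $o(\e_k)$ from $\varphi_{\e_kv^0}(\Y_k)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For a cutoff $\zeta$, symmetry of $\cQ$ gives
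\[
\cQ(\zeta v,\zeta v)\le\cQ(v,\zeta^2v)+C\int|D\zeta|^2|v|^2 .
\]
Strict stability turns this into Caccioppoli's inequality. It applies to difference quotients in $y$, which are again Jacobi fields, and so controls all derivatives in $y$. Strict stability also implies the Legendre--Hadamard condition. Thus the interior equations can be solved for $\partial_\rho^2v$, and the other derivatives are controlled. The linear part is a blow-up limit of $v-v(0)$, so it is a Jacobi field.

(b) The Legendre--Hadamard condition in the direction $\rho$ says that $D^2f(e_j)$ has range $T_j^\perp$. These three spaces span $L^\perp$. So $(e_1,e_2,e_3)\mapsto\sum_jDf(e_j)$ is a submersion, uniformly for nearby spines and integrands.

(c) The set $\varphi_{\e_kv^0}(\Y_k)$ is a junction. Since $D\EE_k(0)=0$, its first variation along an admissible $w$ is $\e_k\cQ_k(v^0,w)+O(\e_k^2)=o(\e_k)$. On the spine the variation field $\ell w$ is an arbitrary vector of $L^\perp$. Hence the left side of \eqref{balance} is $o(\e_k)$, and (b) applies.
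\end{proof}

\begin{lemma}\label{l:basic}
Let $K$ be $F$-minimal and $\eta$-close to $\Y$ in $B_1$, with $\lambda(F)\le\eta$ and $\eta$ small.
\begin{itemize}
\item[(a)] Let $p\in H_j\cap B_{3/4}$ have distance $\rho\ge C\eta$ from $L$. Then $K\cap B_{c\rho}(p)$ is a graph over $T_j$ with slope at most $C\eta/\rho$ and curvature at most $C\eta/\rho^2$. In particular the singular points in $B_{3/4}$ are within $C\eta$ of $L$.
\item[(b)] Every $y\in L\cap B_{1/2}$ is the projection of a singular point in $B_{3/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is (P2). For (b) we use the parity argument of \cite{Sim93}. If the disk $\{\pi p=y,\ |p^\perp|\le1/8\}$ contains no singular point, the same holds for the disks over nearby points. By Sard's theorem one of them meets $K$ in a compact $1$-manifold. By (a) this manifold has exactly three boundary points, which is impossible.
\end{proof}

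The next lemma is a Lipschitz approximation in which the three sheets keep a common boundary.

\begin{lemma}\label{l:param}
Let $K$ be $F$-minimal in $B_2$, with $0\in\Sing K$, $\lambda(F)\le\eta$ and $\eta$ small. Suppose that each $x\in B_{1/2}\cap\Sing K$ is given a number $r(x)\in[0,\eta]$ such that
\begin{equation}\label{flatabove}
K\text{ is $\eta$-close to }x+\Y\text{ in }B_\rho(x)\quad\text{for }r(x)<\rho\le1/2 .
\end{equation}
Let $Z$ be the union of the balls $B_{7r(x)}(x)$. Then there is an admissible $v$ on $Q$, with $\Lip v\le C\eta$ and $|v(0)|\le C\eta\, r(0)$, such that $\widetilde K=\varphi_v(\Y)$ has the following properties.
\begin{itemize}
\item[(a)] $K=\widetilde K$ in $B_{1/20}\setminus Z$. Every singular $x\in B_{1/15}$ is within $r(x)$ of $\varphi_v(L)$.
\item[(b)] Almost everywhere, $|Dv(y,\rho)|$ is at most $C$ times the largest of the three slopes of $\widetilde K$ over $T_j$ at the points $\varphi_v(y+\rho e_j)$.
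\end{itemize}
\end{lemma}

\begin{proof}
For singular points $x,x'\in B_{1/5}$, comparing the cones in \eqref{flatabove} at a common scale gives
\begin{equation}\label{cone}
|x^\perp-x'^\perp|\le C_1\eta\,\big(|\pi x-\pi x'|+r(x)+r(x')\big).
\end{equation}
For $y\in L\cap B_{1/8}$ define, with infima over these singular points,
\[
\varrho(y)=\inf_x\big(r(x)+|y-\pi x|\big),\qquad
V_i(y)=\inf_x\big(x^\perp_i+C_1\eta\,(r(x)+|y-\pi x|)\big),
\]
where $i$ labels orthonormal coordinates on $L^\perp$. The function $\varrho$ is $1$-Lipschitz and $V$ is $C\eta$-Lipschitz. By \eqref{cone},
\begin{equation}\label{Vx}
|V(y)-x^\perp|\le C\eta\,(r(x)+|y-\pi x|)\qquad\text{for all such }x .
\end{equation}
Choosing $x$ almost optimal for $\varrho(y)$, we see that $K$ is $C\eta$-close to $y+V(y)+\Y$ in $B_\rho(y+V(y))$ for $4\varrho(y)<\rho\le1/4$.

By Lemma \ref{l:basic}(a), for $4\varrho(y)<\rho<1/8$ there is a unique small $h_j(y,\rho)\in T_j^\perp$ such that $y+V(y)+\rho e_j+h_j\in K$. It satisfies $|h_j|\le C\eta\rho$ and $|Dh_j|\le C\eta$. Let $\chi$ be a cutoff with $\chi=0$ on $[0,4]$ and $\chi=1$ on $[5,\infty]$. Let $\widetilde K$ be the union of the three sheets
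\[
(y,\rho)\mapsto y+V(y)+\rho e_j+\chi\big(\rho/\varrho(y)\big)h_j(y,\rho).
\]
These are $C\eta$-Lipschitz perturbations of the $H_j$, and their common boundary is the graph of $V$. In the slice $\{\pi p=y\}$, the sets $K$ and $\widetilde K$ can differ only within distance $6\varrho(y)$ of $y+V(y)$. By Lemma \ref{l:basic}(b) this slice contains a singular point $x$, and $\varrho(y)\le r(x)$. With \eqref{Vx}, this proves (a).

The $j$-th sheet is the graph of a $C\eta$-Lipschitz function $u_j(y,t)$ over $\{y+te_j:t\ge e_j\cdot V(y)\}$. Extend $u_j$ to $T_j$. By the contraction principle, the equations
\begin{equation}\label{implicit}
v_j=u_j\big(y,\rho+e_j\cdot\ell v\big),\qquad j=1,2,3,
\end{equation}
have a unique solution $v(y,\rho)$, and $\Lip v\le C\eta$. For $\rho=0$ the solution is $(P_jV(y))_j$, so $v$ is admissible and $\varphi_v$ parametrizes $\widetilde K$. Differentiating \eqref{implicit} gives (b), and \eqref{Vx} bounds $v(0)$.
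\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Write $\lambda=\lambda(F)\le\eta$. For $x\in B_1\cap\Sing K$ and $r\le1$, let $\beta(x,r)$ be the least $\beta$ such that $K$ is $\beta$-close in $B_r(x)$ to $x+\Y$ for some $\Y\in\cC'$ balanced for $F(x,\cdot)$. By Lemma \ref{l:linear}(b), $\beta\le C\eta$, and the optimal junctions are within $C\eta$ of $\cC$. When $B_R(x)\subset B_1$ we define the excess
\[
E(x,R)=(\lambda R)^{1/2}+\sup\Big\{\beta(x',\rho)\Big(\frac\rho R\Big)^{1/4}:x'\in B_R(x)\cap\Sing K,\ \rho\le R\Big\}.
\]
Note that $E\le C\eta^{1/2}$ at all points and scales. We claim that there is $C_0$ such that, for every $\theta\in(0,1/100)$ and all $\eta$ small in terms of $\theta$,
\begin{equation}\label{claim}
\beta(x,\theta R)\le C_0\,\theta\,E(x,R).
\end{equation}
Suppose that this fails for a sequence with $\eta_k\to0$. After rescaling, $x=0$ and $R=1$. Put $\e=\e_k=E_k(0,1)\to0$, so that $\lambda\le\e^2$. Let $\Y_k$ be optimal for $\beta(0,1)$. We may assume that $\Y_k\to\Y\in\cC$. We often omit the index $k$.

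\step{Step 1: approximation.} The optimal junctions at scales $\rho$ and $2\rho$ differ by at most $C\e\rho^{-1/4}$. Summing over dyadic scales, for singular $x\in B_{1/2}$ we get
\begin{equation}\label{weighted}
K\text{ is $C\e\rho^{-1/4}$-close to }x+\Y_k\text{ in }B_\rho(x)\quad\text{for }\e^2\le\rho\le1/2 .
\end{equation}
Apply Lemma \ref{l:param} with $r\equiv\e^2$ and with $C\e^{1/2}$ in place of $\eta$. This gives $v_k$ and $\widetilde K$. In $B_{1/20}$ the set $Z$ is covered by $C\e^{-2(d-1)}$ balls of radius $C\e^2$. By (P1),
\begin{equation}\label{symm}
\Hd^d\big((K\triangle\widetilde K)\cap B_{1/20}\big)\le C\e^2,
\end{equation}
and $K$ is $C\e^2$-close to $\widetilde K$ in $B_{1/25}$. For $\rho\ge C\e^2$ the slopes in Lemma \ref{l:param}(b) are at most $C\e\rho^{-1/4}$, by \eqref{weighted} and Lemma \ref{l:basic}(a). For smaller $\rho$ they are at most $C\e^{1/2}$. So on $B_{1/25}^+$,
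\begin{equation}\label{grad}
|Dv_k|\le C\e\rho^{-1/4},\qquad |v_k(0)|\le C\e^2 .
\end{equation}
Thus $v_k/\e$ is bounded in $C^{3/4}$ and in $H^1$. A subsequence converges uniformly and weakly in $H^1$ to an admissible $v$ with $v(0)=0$.

\step{Step 2: $v$ is a Jacobi field.} Let $w$ be smooth and admissible, with compact support in $B_{1/25}^+$. The field $(\varphi_w-\mathrm{id})\circ\varphi_{v_k}^{-1}$ on $\widetilde K$ extends to a field $X$ supported in $B_{1/20}$, with Lipschitz constant independent of $k$. Then $(\mathrm{id}+tX)\circ\varphi_{v_k}=\varphi_{v_k+tw}$. Since $K$ is minimal, its first variation along $X$ vanishes. By \eqref{symm} and $\lambda\le\e^2$,
\[
D\EE_k(v_k)[w]=O(\e^2),
\]
where $\EE_k$ is computed with $F_k(0,\cdot)$. Since $\Y_k$ is balanced, $D\EE_k(0)=0$. By Taylor's formula and \eqref{grad},
\[
\cQ_k(v_k,w)=O(\e^2)+O\Big(\int|Dv_k|^2\Big)=O(\e^2).
\]
Dividing by $\e$ gives $\cQ(v,w)=0$.

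Let $v^0$ be the linear part of $v$ at the origin. By Lemma \ref{l:linear}(a), $|v-v^0|\le C\theta^2$ on $B_{2\theta}^+$, with $C$ independent of $\theta$. So in $B_\theta$ the sets $K$ and $\varphi_{\e v^0}(\Y_k)$ are within distance $C\e\theta^2+o(\e)$ of each other. By Lemma \ref{l:linear}(c), $\beta(0,\theta)\le C\theta\e+o(\e)$. This is a contradiction if $C_0>C$, and \eqref{claim} follows.

\step{Step 3: decay.} Let $x'\in B_{\theta R/2}(x)$ be singular, let $\rho\le\theta R/2$, and put $R'=\rho/\theta\le R/2$. From the definition, $E(x',R')\le(R/R')^{1/4}E(x,R)$. Hence \eqref{claim} gives
\[
\beta(x',\rho)\Big(\frac{2\rho}{\theta R}\Big)^{1/4}\le C_0\theta\Big(\frac{2R'}R\Big)^{1/4}E(x',R')\le2C_0\theta\,E(x,R).
\]
Therefore $E(x,\theta R/2)\le(2C_0\theta+\theta^{1/2})E(x,R)$. Fix $\theta$ so that the factor is at most $(\theta/2)^{1/4}$, and then fix $\eta$. Iterating,
\begin{equation}\label{decay}
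\beta(x,r)\le C\eta^{1/2}r^{1/4}\qquad\text{for }x\in B_{1/2}\cap\Sing K,\ r\le1/2 .
\end{equation}

\step{Step 4: regularity.} By \eqref{decay}, the optimal junctions at $x$ converge as $r\to0$ to a balanced junction $\Y_x$. Moreover $K$ is $C\eta^{1/2}r^{1/4}$-close to $x+\Y_x$ in $B_r(x)$, and $|\Y_x-\Y_{x'}|\le C\eta^{1/2}|x-x'|^{1/4}$. Apply Lemma \ref{l:param} with $r\equiv0$ and the junction at the origin. We find $K=\varphi_v(\Y)$ in $B_{1/20}$, with $\Lip v\le C\eta^{1/2}$.

Let $p\in K$ have distance $\rho$ from $\Sing K$, attained at $x$. By Lemma \ref{l:basic}(a), $T_pK$ is within $C\rho^{1/4}$ of the corresponding plane of $\Y_x$, and the curvature at $p$ is at most $C\rho^{-3/4}$. So the tangent plane is $C^{1/4}$ on each sheet up to its boundary. By \eqref{implicit}, $v\in C^{1,1/4}$.

As in Step 2, $v$ is a weak solution of $D\EE(v)=0$ among admissible fields, now for the full integrand $F$. The principal part of the linearized system has H\"older coefficients that are uniformly close to those of the coercive form $\cQ$. The boundary conditions are Dirichlet for the $\cV^\perp$ component and natural for the $\cV$ component. Difference quotients in $y$ and the Schauder estimates for such systems \cite{ADN} give $v\in C^{2,1/4}$, and then $v\in C^\infty$. The tangent junction at a singular point $x$ is $\Y_x$, which is balanced.
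\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{s:A}

We recall what is needed about the area. Sets that are minimal for $F\equiv1$ are called \emph{area-minimal}.

\begin{itemize}
\item[(A1)] \emph{Compactness} \cite{Dav03}. If $K_k$ is $F_k$-minimal in $U$ and $F_k\to1$ uniformly, a subsequence converges locally in Hausdorff distance to an area-minimal set. Indeed, the $K_k$ are quasiminimal for the area with constants tending to $1$.
\item[(A2)] \emph{Simon's theorem} \cite{Sim93}; see also \cite{CES}. There are $\eta_S,a,C>0$ such that the following holds. If $K$ is area-minimal and $\eta_S$-close to a standard junction in $B_1$, and $x\in B_{1/4}\cap\Sing K$, then $K$ is $C\rho^a$-close in $B_\rho(x)$ to $x+\Y_x$ for all $\rho\le1/4$, with $\Y_x$ standard.
\item[(A3)] \emph{Stratification} \cite{Sim93,Whi}. The points of an area-minimal set at which no tangent cone is a plane or a standard junction form a relatively closed set of dimension at most $d-2$.
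\item[(A4)] \emph{Taylor's classification} \cite{Tay1}. The two-dimensional area-minimal cones in $\R^3$ are the planes, the standard junctions and the tetrahedral cones. The last have the largest density.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The statement is local. After rescaling we may assume that $\|F-1\|_{C^3}\le2\delta$, including the derivatives in $x$. This bound persists when we pass to smaller balls and rescale. By (P2), in the convergence (A1) limits of singular points are singular.

\step{Step 1: flatness at one scale implies flatness at all scales.} Let $\eta>0$. We claim that there are $\eta_1,\delta>0$ with the following property. If $K$ is $\eta_1$-close to a standard junction in $B_1$, then for every singular $x\in B_{1/8}$ and every $\rho\le1/8$, it is $\eta$-close in $B_\rho(x)$ to $x+\Y$ for some standard $\Y$.

First let $K$ be area-minimal. By Lemma \ref{l:basic}(a) and (A2), the closeness at scale $\rho$ is at most $C\min\{\eta_1/\rho,\rho^a\}$. Choose $\eta_1\le\min\{\eta/8,\eta_S/2\}$ so that this is at most $\eta/2$ for all $\rho$. Then choose $\theta<1/8$ with $C\theta^a\le\eta_1/2$. By (A1), for $\delta$ small an $F$-minimal set is $\eta$-close to a standard junction at each scale $\rho\in[\theta,1/8]$ about $x$, and $\eta_1$-close at scale $\theta$. We can therefore repeat the argument in $B_\theta(x)$, and so on. At scales between $\theta^m/8$ and $\theta^m$ the closeness is at most $8\eta_1\le\eta$. This proves the claim.

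Take $\eta$ as in Theorem \ref{thm:C} for the area and the family of standard junctions. Together with Lemma \ref{l:basic} and (P2), the claim gives $\eta_1,\kappa>0$ with the following property. Suppose that $K$ is $\eta_1$-close in $B_r(x)$ to $x+Z$, where $Z$ is a plane or a standard junction. Then $B_{\kappa r}(x)$ contains no point of $S$, and $B_{\kappa r}(x)\cap\Sing K$ lies in a $1$-Lipschitz graph over a $(d-1)$-plane. We call such a ball $B_{\kappa r}(x)$ \emph{good}.

\step{Step 2: a covering.} Put $s=d-2+\gamma$. We claim that there are $M,\vartheta,\delta>0$ such that, if $K$ is $F$-minimal in $B_2$, then $K\cap\overline{B_1}$ is covered by at most $M$ good balls and by balls $B_{r_i}(x_i)$ with
\begin{equation}\label{cover}
x_i\in\overline{B_1},\qquad\vartheta\le r_i\le1/4,\qquad\sum_ir_i^s\le1/2 .
\end{equation}
Otherwise there is a sequence of counterexamples with $M_k\to\infty$ and $\vartheta_k,\delta_k\to0$. By (A1) it converges to an area-minimal set $K_\infty$. The exceptional set in (A3) meets $\overline{B_1}$ in a compact $\Hd^s$-null set. Cover it by finitely many open balls with centers in $\overline{B_1}$, $r_i\le1/4$ and $\sum r_i^s\le1/2$. Every other point $x$ of $K_\infty\cap\overline{B_1}$ has a radius $r$ such that $K_\infty$ is $\eta_1/4$-close in $B_{2r}(x)\subset B_2$ to a plane or a standard junction centered at $x$. Finitely many of the balls $B_{\kappa r}(x)$ complete the covering. For large $k$ the same balls cover $K_k\cap\overline{B_1}$, and those of the second kind are good for $K_k$. This is a contradiction.

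\step{Step 3: proof of {\rm(i)} and {\rm(ii)}.} We iterate the covering, as is usual in dimension estimates; compare \cite{Whi}. Apply Step 2 to $B_1$, then to each of the balls \eqref{cover}, and so on. The balls of generation $m$ satisfy $\sum r^s\le2^{-m}$.

Given $t<1$, stop each branch at the first ball of radius at most $t$. The stopped balls have radii at least $\vartheta t$ and satisfy $\sum r^s\le1$, so there are at most $(\vartheta t)^{-s}$ of them. They cover $S\cap\overline{B_1}$, which proves (ii).

The rest of $\overline{B_1}\cap\Sing K$ lies in good balls. Each ball of radius $r>t$ in the construction contributes at most $M$ good balls, of radius at most $r$. The singular points in them can be covered by $CM(r/t)^{d-1}$ balls of radius $t$. Since $s<d-1$, the total number is at most
\[
CMt^{1-d}\sum r^{s}\le2CMt^{1-d}.
\]
Adding the stopped balls proves (i).

\step{Step 4: proof of {\rm(iii)}.} Let $\eta'>0$. We claim that, for $\delta$ small, $K$ is $\eta'$-close to a tetrahedral cone with vertex $x$ in $B_r(x)$, whenever $x\in S$, $K$ is minimal in $B_R(x)$ and $r\le\delta R$.

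If not, rescaling counterexamples by $r$ and using (A1) gives an area-minimal set $K_\infty\ni0$ in $\R^3$ that is not a tetrahedral cone with vertex $0$. No tangent cone of $K_\infty$ at $0$ is a plane or a junction, since otherwise $x$ would lie in a good ball. By (A4), the density of $K_\infty$ at $0$ is the tetrahedral one. A blow-down of $K_\infty$ is an area-minimal cone, so the density at infinity is not larger. By the monotonicity formula for the area, $K_\infty$ is a cone with vertex $0$, hence tetrahedral. This proves the claim.

Take $\eta'\le\gamma$ small. For all small $r$, the set $K\cap B_{r/2}(x)\setminus B_{r/4}(x)$ is then covered by good balls of radius comparable to $r$. Thus $x$ is isolated in $S$. By Theorem \ref{thm:C}, the singular set in each such annulus consists of four arcs that make a small angle with the radial direction. These arcs join to four curves ending at $x$, each of length at most $2r$ in $B_r(x)$.
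\end{proof}

\section{Triple junctions in codimension one: proof of Theorem \ref{thm:B}}\label{s:B}

Let $n=d+1$, and let $F$ be autonomous and elliptic. We number the $e_j$ in the order given by the rotation $J$, with indices modulo $3$. Let $C_j$ be the chamber of $\R^n\setminus\Y$ between $H_j$ and $H_{j+1}$, so that $\nu_j$ points into $C_j$. For a balanced junction the chambers are convex. Indeed, $e\mapsto Df(e)$ induces an odd homeomorphism of the circle of directions, and the three pairwise independent vectors $Df(e_j)$ add up to zero. So the $e_j$ do not lie in a closed half-plane.

Ellipticity and evenness give, for all unit vectors $\nu$,
\begin{equation}\label{bregman}
c\,|\nu-\nu_j|^2\le F(\nu)-\xi_j\cdot\nu\le C|\nu-\nu_j|^2 .
\end{equation}
We identify $v_j$ with its component along $\nu_j$, and we regard $\nabla v_j$ as a vector in $T_j$.

\begin{lemma}\label{l:calibrated}
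Every hyperplane through the origin contains a face of a calibrated junction. Calibrated junctions are strictly stable, and
\begin{equation}\label{Qcal}
\cQ(v,v)=\sum_j\int D^2F(\nu_j)(\nabla v_j,\nabla v_j).
\end{equation}
\end{lemma}

\begin{proof}
Let $W$ be the convex body with support function $F$. It is smooth, strictly convex and symmetric, and $DF(\nu)$ is the point of $\partial W$ with outer normal $\nu$. Given $\nu_1$, put $\xi_1=DF(\nu_1)$. The set $\{\xi\in\partial W:-\xi_1-\xi\in\partial W\}$ is compact, and it is nonempty because $\partial W$ is connected. Let $\xi_2$ maximize $\nu_1\cdot\xi$ on it, and put $\xi_3=-\xi_1-\xi_2$.

No two of the $\xi_j$ are equal or opposite, so their normals $\nu_j$ are pairwise independent. By the Lagrange multiplier rule, $\nu_1$ lies in the span of $\nu_2$ and $\nu_3$. Take this span as $L^\perp$ and set $e_j=J^{-1}\nu_j$. This junction has $\tau=0$.

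For a compactly supported admissible $v$, let $n_j$ be the normal to $\varphi_v(H_j)$ with length equal to the Jacobian. Then
\begin{equation}\label{split}
\EE(v)-\EE(0)=\sum_j\int\big(F(n_j)-\xi_j\cdot n_j\big)+\sum_j\xi_j\cdot\int(n_j-\nu_j).
\end{equation}
By the divergence theorem in the chambers, $\int(n_j-\nu_j)$ does not depend on $j$. So the last sum vanishes when $\tau=0$. The component of $n_j$ in $T_j$ is $-\nabla v_j+O(|Dv|^2)$, and \eqref{Qcal} follows.
\end{proof}

\begin{remark}\label{r:unstable}
For a balanced junction in $\R^3$, the last sum in \eqref{split} equals $\pm\frac12|\tau|\int_L\det(V,V')$, where $V=\ell v$. This term has no sign, and it scales like the Dirichlet energy. Let $\nu_1,\nu_2,\nu_3$ be horizontal and at $120^\circ$, and let $b\neq0$ be vertical. Choose $W$ to have the boundary points $\pm(\nu_j+b)$, with normals $\pm\nu_j$ and very small radii of curvature there. The standard junction is then balanced, but bending its spine into a helix lowers the energy.
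\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Part (i) is in Lemma \ref{l:calibrated}. For (ii) we shall verify the hypothesis of Theorem \ref{thm:C} with $\cC=\{\Y_0\}$. In Step 1, $o(1)$ denotes quantities that tend to zero with $\eta$.

\step{Step 1: $K$ separates the three chambers.} Let $B=B_1$. By Lemma \ref{l:basic}(a), outside a thin tube around $L$ the set $K$ consists of three almost flat graphs. By (P1) its measure in the tube is $o(1)$. Thus $\FF(K\cap B)=\FF(\Y_0\cap B)+o(1)$.

Suppose that the two sides of the $j$-th graph lie in the same component of $B\setminus K$. Choose a map $g_0:K\cap\overline B\to\Y_0\cap\overline B$ with bounded Lipschitz constant and $|g_0-\mathrm{id}|\le C\eta$. We can require that it sends $K\cap\partial B$ into $\partial B$, and that it is a homeomorphism over a small disk in $H_j$. Let $A$ be obtained from $\Y_0\cap\overline B$ by removing the open half-disk $(H_j\setminus L)\cap B$. Then $A$ is homotopy equivalent to $S^{d-1}$.

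By Hopf's extension theorem \cite[Ch.~VIII]{HW}, the only obstruction to extending $g_0|_{K\cap\partial B}$ to a map $K\cap\overline B\to A$ is a class in
\[
\check H^d(K\cap\overline B,K\cap\partial B;\mathbb Z)\cong\widetilde H_0(B\setminus K;\mathbb Z).
\]
By naturality, this is the class carried by the small disk. Under Alexander duality it is the difference of two points on opposite sides of that disk, so it vanishes. The extension can be taken Lipschitz, since $A$ is a Lipschitz neighbourhood retract.

Join this extension to the identity in the shell $B_{1+\eta}\setminus B$, with bounded Lipschitz constant there. The resulting competitor has energy at most $\FF(\Y_0\cap B)-\FF(H_j\cap B)+o(1)$ in $B_{1+\eta}$. This contradicts minimality.

So we can split $B\setminus K$ into three sets $E_1,E_2,E_3$, each a union of components, such that $E_j$ contains the bulk of $C_j\cap B$. Let $S_j\subset K$ be the common reduced boundary of $E_{j-1}$ and $E_j$, with unit normal $\nu$ pointing into $E_j$. Then
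\begin{equation}\label{gauss}
D\chi_{E_j}=\nu\,\Hd^d\res S_j-\nu\,\Hd^d\res S_{j+1}.
\end{equation}
For a junction $\Y$ near $\Y_0$, and with the integrand frozen at the point under consideration, define the \emph{excess measure}
\[
\mu_\Y=F(\nu)\,\Hd^d\res K-\sum_j\xi_j\cdot\nu\,\Hd^d\res S_j .
\]
By \eqref{bregman}, $\mu_\Y$ is comparable to $|\nu-\nu_j|^2\Hd^d$ on $S_j$ and to $\Hd^d$ on the rest of $K$. The description of $K$ at the start of this step gives $\mu_{\Y_0}(B_1)=o(1)$.

\step{Step 2: small excess implies flatness.} We claim that for every $\eta_0>0$ there is $e_0>0$ with the following property. If $x\in\Sing K$ and $\mu_\Y(B_{2\rho}(x))\le e_0\rho^d$, then $K$ is $\eta_0$-close to $x+\Y$ in $B_\rho(x)$, and the points of $x+C_j$ in this ball at distance more than $\eta_0\rho$ from $x+\Y$ belong to $E_j$.

Take a sequence with $x=0$, $\rho=1$ and excess tending to zero. By (P1), we may assume that the sets $E_j$ converge in $L^1$ to sets $E_j^\infty$, and that $\Hd^d\res S_j$ converges to a measure $\sigma_j$. Also by (P1), $K$ converges to the support of $\sigma_1+\sigma_2+\sigma_3$. By \eqref{gauss},
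\[
D\chi_{E_j^\infty}=\nu_j\sigma_j-\nu_{j+1}\sigma_{j+1}.
\]
Since $C_j$ is convex, $\chi_{E_j^\infty}$ is nondecreasing in every direction of $C_j$. If all three phases have positive measure in every neighbourhood of $0$, it follows that $E_j^\infty\supset C_j\cap B_2$. Then equality holds and $K\to\Y$, as claimed.

Otherwise one phase is absent near $0$, and two of the measures $\sigma_j$ vanish there. The limit of $K$ near $0$ is then a hyperplane. By (P2), $0$ is a regular point for large index, which is a contradiction.

\step{Step 3: decay of the excess.} We claim that there are $\theta,\e_0>0$ with the following property. Let $K$ be $F$-minimal in $B_2$ with a partition as above, and let $0\in\Sing K$. Let $\Y$ be balanced for $F(0,\cdot)$, and suppose that
\[
\|F-F_0\|_{C^3}+|\Y-\Y_0|+\e\le\e_0,\qquad\mu_\Y(B_2)\le\e^2,\qquad\lambda(F)\le\e^3 .
\]
Then there is $\Y'$, balanced for $F(0,\cdot)$, with
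\begin{equation}\label{exdecay}
|\Y'-\Y|\le C\e,\qquad\mu_{\Y'}(B_{2\theta})\le\theta^{d+1}\e^2 .
\end{equation}
We argue by contradiction, along a sequence with $F_k\to F_0$, $\Y_k\to\Y_0$ and $\e=\e_k\to0$. The number $\theta$ is fixed at the end. Write $\mu_k=\mu_{\Y_k}$ and assume that $\e^{-2}\mu_k$ converges weakly to a measure $\mu$. Freezing $F_k$ at the origin changes the energies below by $o(\e^2)$.

\smallskip
\noindent\emph{Approximation.} Fix $\eta_0$ small enough for Lemma \ref{l:param}, and take $e_0$ from Step 2. For singular $x\in B_{1/2}$ let
\[
r(x)=\sup\big(\{0\}\cup\{\rho\le1/2:\mu_k(B_{2\rho}(x))>e_0\rho^d\}\big)\le C\e^{2/d}.
\]
By Step 2, Lemma \ref{l:param} applies and gives $v_k$, $\widetilde K$ and $Z$. Outside $Z$ the sets $E_j$ agree with the chambers of $\widetilde K$, again by Step 2. By Vitali's lemma, $Z$ is covered by balls $B_{Cr_i}(x_i)$ such that the balls $\overline{B_{2r_i}}(x_i)$ are disjoint and $r_i^d\le C\mu_k(\overline{B_{2r_i}}(x_i))$. So for every $A\subset B_{1/20}$,
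\begin{equation}\label{bad}
\Hd^d\big((K\cup\widetilde K)\cap Z\cap A\big)\le C\mu_k(A^*),\qquad|Z|\le C\sum_ir_i^{d+1}=o(\e^2),
\end{equation}
where $A^*$ is the $C\e^{2/d}$-neighbourhood of $A$.

By \eqref{bregman}, \eqref{bad} and Lemma \ref{l:param}(b), $\int|Dv_k|^2\le C\e^2$ on $B_{1/25}^+$. Since the $v_k$ are uniformly Lipschitz, $v_k\to0$ uniformly there. The same bounds control the integral of $|Dv_k|^2$ over a half-shell by the $\mu_k$-measure of a slightly larger shell. Let $m_k\in\cV$ be the mean of $v_k$ on the flat part of the boundary of $B_{1/25}^+$. A subsequence of $(v_k-m_k)/\e$ converges weakly in $H^1$ to an admissible $v$.

For $s<1/25$ put
\[
\cD(w,s)=\frac12\sum_j\int_{B_s^+}D^2F_0(\nu_j)(\nabla w_j,\nabla w_j).
\]
Let $G_k$ be the set of $(y,\rho)\in B^+_{1/25}$ where $|Dv_k|\le\e^{1/2}$ and all three image points lie outside $Z$. Its complement has measure $O(\e)$. Let $G_k'\subset K$ be its image. Over $G_k$, the density of $\mu_k$ on the $j$-th sheet is $(\frac12+o(1))D^2F_0(\nu_j)(\nabla v_{k,j},\nabla v_{k,j})$. By lower semicontinuity,
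\begin{equation}\label{lsc}
\liminf_k\ \e^{-2}\mu_k(G_k'\cap B_s)\ge\cD(v,s).
\end{equation}

\smallskip
\noindent\emph{Comparison.} Fix $s\in(1/30,1/25)$ with $\mu(\partial B_s)=0$, a small $\sigma>0$, and an admissible $w\in C^1$. Put $A=B_{s+2\sigma}\setminus B_{s-3\sigma}$. Let $\chi$ be a cutoff equal to $1$ on $B^+_{s-2\sigma}$ and $0$ outside $B^+_{s-\sigma}$, and set
\[
v_k'=\chi\,(m_k+\e w)+(1-\chi)v_k,\qquad K'=\varphi_{v_k'}(\Y_k).
\]
For large $k$, $\Lip v_k'\le C\eta_0$. Let $S_j'$ be the sheets of $K'$, let $E_j'$ be its chambers, and let $\mu_k'$ be its excess measure.

Extend $\varphi_{v_k}$ to a bi-Lipschitz map $\psi$ of $\R^n$, and let $\Pi$ be a Lipschitz retraction onto $\Y_k$. The map $\Psi=\varphi_{v_k'}\circ\Pi\circ\psi^{-1}$ takes values in $K'$. On $K\cap B_{s+\sigma}$ it moves points by $o(1)$, and it fixes the points of $K\cap\widetilde K$ outside $B_s$. Let $\zeta$ be a cutoff equal to $1$ on $B_s$ and $0$ outside $B'=B_{s+\sigma}$. We test minimality with $g=\mathrm{id}+\zeta(\Psi-\mathrm{id})$, whose Lipschitz constant on $K$ is bounded independently of $\sigma$ for large $k$. The image of $K\cap B'$ lies in $K'\cap B'$, apart from the image of $K\cap Z\cap B'\setminus B_s$. By \eqref{bad},
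\begin{equation}\label{compare}
\FF(K\cap B')\le\FF(K'\cap B')+C\mu_k(A)+o(\e^2).
\end{equation}

Now put $a_j=\int_{S_j}\zeta\nu-\int_{S_j'}\zeta\nu$. In $B'\setminus B_s$, the sets $S_j$ and $S_j'$ differ only inside $Z$. So by the definition of the excess, \eqref{compare} gives
\begin{equation}\label{compare2}
\mu_k(B')+\sum_j\xi_j\cdot a_j\le\mu_k'(B')+C\mu_k(A)+o(\e^2).
\end{equation}
By \eqref{gauss} and \eqref{bad},
\[
|a_j-a_{j+1}|=\Big|\int(\chi_{E_j}-\chi_{E_j'})\nabla\zeta\Big|\le C\sigma^{-1}|Z|=o(\e^2).
\]
Hence $\sum_j\xi_j\cdot a_j=\tau_k\cdot a_1+o(\e^2)$, where $\tau_k$ is the vector $\tau$ of $\Y_k$. It is parallel to the spine, and $\tau_k\to0$ because $\Y_0$ is calibrated.

Replacing $S_1$ by the first sheet of $\widetilde K$ changes $a_1$ by $O(\e^2)$. After this replacement,
\[
\tau_k\cdot a_1=-\int\tau_k\cdot\nabla(v_{k,1}-v'_{k,1})+O\Big(|\tau_k|\int|Dv_k|^2+|Dv_k'|^2\Big).
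\]
The first integral is zero, since it integrates a derivative along the spine of a compactly supported function. Thus $\sum_j\xi_j\cdot a_j=o(\e^2)$. Dividing \eqref{compare2} by $\e^2$ and letting $k\to\infty$, we get
\[
\mu(B_s)\le\cD(w,s)+C\mu(\overline A)+C\int_{B^+_{s+2\sigma}\setminus B^+_{s-3\sigma}}\big(|Dw|^2+\sigma^{-2}|v-w|^2\big).
\]
By density this holds for all admissible $w\in H^1$. If $w=v$ near the sphere of radius $s$ and outside it, we can let $\sigma\to0$ and obtain
\begin{equation}\label{upper}
\mu(B_s)\le\cD(w,s).
\end{equation}

\smallskip
\noindent\emph{Conclusion of the step.} By \eqref{lsc} and \eqref{upper}, $v$ minimizes $\cD$. By \eqref{Qcal}, it is a Jacobi field of $\Y_0$. Taking $w=v$ gives equality in \eqref{lsc} and \eqref{upper}. Therefore $\mu_k(B_s\setminus G_k')=o(\e^2)$, and $1_{G_k}Dv_k/\e\to Dv$ strongly in $L^2_{\rm loc}(B_s^+)$.

Let $v^0$ be the linear part of $v$ at the origin, and let $\Y_k'$ be given by Lemma \ref{l:linear}(c). Then $|\Y_k'-\Y_k|\le C\e$, and the normals of $\Y_k'$ are $\nu_j-\e\nabla v^0_j+o(\e)$. By \eqref{bregman} and Lemma \ref{l:linear}(a), for $\theta<1/200$,
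\[
\mu_{\Y_k'}(B_{2\theta})\le C\e^2\int_{B^+_{3\theta}}|Dv-Dv^0|^2+o(\e^2)\le C\theta^{d+2}\e^2+o(\e^2).
\]
Fix $\theta$ with $C\theta<1$. Then \eqref{exdecay} holds for large $k$, which is the desired contradiction.

\step{Step 4: iteration.} Let $x\in B_{1/4}\cap\Sing K$. By Lemma \ref{l:linear}(b) and Step 1, the hypotheses of Step 3 hold in $B_{1/2}(x)$, after rescaling, with a junction $\Y^{(0)}$ close to $\Y_0$ and a number $\e$ that tends to zero with $\eta$. Apply Step 3 repeatedly, with $R_m=\theta^m/4$ and $\e_m=\theta^{m/3}\e$. We obtain balanced junctions $\Y^{(m)}$ with
\[
\mu_{\Y^{(m)}}(B_{2R_m}(x))\le R_m^d\,\e_m^2,\qquad|\Y^{(m+1)}-\Y^{(m)}|\le C\e_m .
\]
The iteration can continue, since $\lambda(F)R_m\le\e_m^3$ and all the $\Y^{(m)}$ stay within $C\e$ of $\Y^{(0)}$. Hence $\rho^{-d}\mu_{\Y_0}(B_{2\rho}(x))\to0$ as $\eta\to0$, uniformly in $x$ and in $\rho\le1/4$.

By Step 2, $K$ is then as close as we wish to $x+\Y_0$ in all the balls $B_\rho(x)$. By Lemma \ref{l:basic} there is a singular point $x_0$ with $|x_0|\le C\eta$. Theorem \ref{thm:C}, applied in $B_{1/4}(x_0)$, describes $K$ in $B_{1/160}(x_0)\supset B_{1/200}$ and completes the proof.
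\end{proof}

\end{document}
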